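# Analyticity of CR maps in arbitrary dimension and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth CR map from a minimal real-analytic CR manifold into a real-analytic set without complex curves is real-analytic everywhere. A finite, locally uniform order of smoothness suffices, and the maps are determined by jets of locally bounded order. For general targets, a smooth CR map is either analytic everywhere or can be deformed holomorphically on a dense open set. In particular, smooth CR diffeomorphisms between minimal holomorphically nondegenerate manifolds are analytic in every codimension.

## 1. Results

Throughout, $M\subset\mathbb C^N$ is a real-analytic generic submanifold, **minimal at every point**. Every real-analytic CR manifold embeds locally as a generic submanifold, so genericity is no restriction in local statements.

The target $M'\subset\mathbb C^{N'}$ is a real-analytic set: locally it is the zero set of a real-valued real-analytic function $\rho(w,\bar w)$. We call $M'$ *globally defined* if one function $\rho$ on a neighbourhood of $M'$ suffices. Real-analytic submanifolds are globally defined, by the squared distance. No relation between $N$ and $N'$ is assumed.

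**Theorem 1.** *Suppose that $M'$ contains no complex curve. Every point of $M\times M'$ has a neighbourhood $\mathcal N$ and an integer $k$ such that, for all $(q,q')\in\mathcal N$:*

*(a) every germ of a $C^k$ CR map $(M,q)\to(M',q')$ is real-analytic;*

*(b) two such germs with the same $k$-jet at $q$ coincide.*

*In particular, every $C^\infty$ CR map $M\to M'$ extends holomorphically to a neighbourhood of $M$.*

Call a CR map $f$ *deformable at $q$* if there is a germ of a CR map $D:(M\times\mathbb C,(q,0))\to M'$ with $D(x,0)=f(x)$ and $\partial_tD(q,0)\ne0$. We require $D$ to be $C^1$, and $C^\infty$ if $f$ is $C^\infty$. Then $D(q,\cdot)$ is a complex curve in $M'$ through $f(q)$.

**Theorem 2.** *Let $M$ be connected, $M'$ globally defined, and $f:M\to M'$ a $C^\infty$ CR map. Then $f$ is real-analytic on all of $M$, or $f$ is deformable at every point of a dense open subset of $M$.*

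**Corollary 3.** *Let $M$ be connected, and let $M'$ be a connected, holomorphically nondegenerate, real-analytic generic submanifold. Let $f:M\to M'$ be a $C^\infty$ CR map whose differential at some point maps $TM$ onto $TM'$ and $T^cM$ onto $T^cM'$. Then $f$ is real-analytic. This applies to every $C^\infty$ CR diffeomorphism.*

**Corollary 4.** *Let $\Omega\subset\mathbb C^N$, $N\ge2$, and $\Omega'\subset\mathbb C^{N'}$ be bounded domains with smooth real-analytic boundaries. There is $k$ such that every proper holomorphic map $\Omega\to\Omega'$ of class $C^k(\overline\Omega)$ extends holomorphically past $\overline\Omega$.*

The integer $k$ is not effective. Continuity does not suffice in Corollary 4, even for balls [Do]. Minimality cannot be dropped from Corollary 3 [KL].

### Previous results

*Equal dimensions.* The reflection principle of Lewy and Pinchuk was extended to essentially finite manifolds by Baouendi, Jacobowitz and Treves [BJT]. General criteria requiring finiteness at the point considered are in [Da, MMZ1]. Merker [Me1] proved analyticity of smooth CR diffeomorphisms between minimal holomorphically nondegenerate *hypersurfaces*. Corollary 3 extends this to all codimensions. Diederich and Pinchuk [DP] treated continuous maps between equidimensional hypersurfaces without complex curves.

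*Different dimensions.* For strictly pseudoconvex hypersurfaces, Forstnerič [Fo] proved analyticity on a *dense open subset*, and Huang [Hu] obtained this under finite smoothness. More general dense-open results are in [CPS, Da, Mi].

Analyticity at every point was a long-standing conjecture even for strictly pseudoconvex hypersurfaces. Pinchuk and Sukhov [PS] proved that case when $N'<2N$. Meylan, Mir and Zaitsev [MMZ2] proved everywhere analyticity for real-*algebraic* targets without complex curves. Lamel and Mir [LM] proved convergence of *formal* maps into analytic targets without complex curves, which leaves a possible flat error for smooth maps. Theorem 1(a) proves the conjecture, with no convexity, algebraicity or dimension assumption.

Theorem 1(b) was known for sphere targets [MZ] and for Nash targets [LMR].

### Method

Where $f$ is not deformable, it generically satisfies a nondegenerate reflection identity (§4). This uses the double reflection of [Fo, Za] and the deformation viewpoint of [Mi, LM]. We iterate the identity along Segre chains [BER1], written as compositions of flows as in [Me2]. This places the restrictions of $f$ to complex lines through generic points in a finite-dimensional family of analytic curves (§5).

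As the base point approaches a degenerate point, the radii of convergence may shrink to zero, and continuations may leave the domain of $\rho$. The main new ingredient, Lemma 5, shows that bounds on finitely many derivatives prevent this along all but countably many rays. We choose rays inside the wedge to which $f$ extends, pass to the limit, and conclude by o-minimality (§6).

## 2. Tools

We use two standard facts about CR functions. A $C^k$ CR function $u$ on $M$ satisfies $du=\sum(\partial_ju)\,dz_j$, where the $\partial_ju$ are CR of class $C^{k-1}$. The operators $\partial_j$ can be realized by real-analytic complex vector fields on $M$.

**(F1) Wedge extension** ([Tu]; [BER2, Chapters VII–VIII]). Continuous CR functions on a given neighbourhood of $q\in M$ extend uniquely to holomorphic functions on a common wedge with edge $M$ at $q$. If $u$ is $C^k$, the derivatives of its extension of order at most $k$ are continuous up to the edge. The wedge contains $V+\Gamma$, where $V$ is a neighbourhood of $q$ in $M$ and $\Gamma\subset\mathbb C^N$ is a truncated open convex cone.

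**(F2) Reflection.** Let $u,v$ be continuous vector-valued CR functions with $u(x)=\Phi(x,\overline{v(x)})$, where $\Phi$ is real-analytic and is holomorphic in its second argument. Then $u$ is real-analytic.

Indeed, by (F1), CR functions extend to a wedge in the complexification of the real manifold $M$, and their conjugates extend to the opposite wedge. The edge-of-the-wedge theorem applies.

*Definable* means definable in the o-minimal structure $\mathbb R_{\rm an}$, that is, globally subanalytic. A function that is polynomial in some variables and analytic near a compact box in the others is definable over that box. We use cell decomposition, dimension theory, and the following three theorems.

**(O1)** [vdD1] The members of a definable family of sets have a bounded number of connected components.

**(O2)** [LS, vdD2] The Hausdorff limits of members of a uniformly bounded definable family of compact sets all belong to one definable family. A limit of members of dimension at most $d$ has dimension at most $d$.

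**(O3)** (Tamm's theorem with parameters [DM].) For a definable family of functions $\varphi_\mu$ there is $k$ such that, whenever $\varphi_\mu$ is defined and $C^k$ near a point, it is real-analytic near that point.

## 3. A lemma in one variable

The functions $e^{-1/\varepsilon}/(\tau-\varepsilon)$ have Taylor coefficients at $0$ tending to zero as $\varepsilon\to0^+$, but their poles approach the origin. They remain small along every ray except one. The next lemma shows that this behaviour is general.

**Lemma 5.** *For each $d\ge1$ there is $K=K(d)$ with the following property. Let $P_\nu(\tau,u)$ be monic polynomials of degree $d$ in $\tau$, with coefficients holomorphic and uniformly bounded on $|u|<\delta$. Let $u_\nu$ be holomorphic germs at $\tau=0$ such that*
$$P_\nu(\tau,u_\nu(\tau))\equiv0,\qquad u_\nu(0)\to0,\qquad \sup_\nu|u_\nu^{(i)}(0)|<\infty\quad(i\le K).$$
*After passing to a subsequence, the following holds for all but finitely many directions $\theta$, and along every further subsequence. If $s_\nu\to0^+$ and $u_\nu$ extends as a continuous solution of $P_\nu=0$ along $[0,s_\nu e^{i\theta}]$, then $u_\nu(s_\nu e^{i\theta})\to0$.*

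*Proof.* Put
$$n_d=d+1,\qquad n_{j-1}=(j+1)(n_j+1)\quad(1\le j\le d),\qquad K=n_0.$$
We suppress the index $\nu$. The constants $c,C>0$ are independent of $\nu$, and inequalities are asserted for large $\nu$.

Let $T$ be the Taylor polynomial of $u$ of degree $K$. Write
$$Q(\tau,y)=P(\tau,T(\tau)+y)=\sum_j a_j(\tau)y^j,\qquad a_j(\tau)=\sum_i a_{ij}\tau^i.$$
The functions $Q$ are uniformly bounded on a fixed bidisc. Set
$$\|a_j\|_s=\max_{i\le K}|a_{ij}|s^i.$$
Since $u-T=O(\tau^{K+1})$, we have $\|a_0\|_s=0$.

The coefficient of $\tau^d$ in $P(\tau,T(0))=Q(\tau,T(0)-T(\tau))$ is $1$. It is a linear combination, with bounded coefficients, of the $a_{ij}$ with $i+j\le d$. Thus, along a subsequence,
$$|a_{i_0j_0}|\ge c\quad\text{for fixed }i_0,j_0\le d.\tag{1}$$

Consider the truncations $\sum_{i\le K}a_{ij}\tau^i$, $j\le d$, that are not identically zero. Pass to a subsequence on which the arguments of their nonzero roots converge. Exclude the finitely many limit directions. For any other $\theta$, each root $b$ satisfies $|se^{i\theta}-b|\ge c(s+|b|)$. Factoring the truncations gives, for small $s$ and $j\le d$,
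$$c\|a_j\|_s-Cs^{K+1}\le |a_j(se^{i\theta})|\le C\|a_j\|_s+Cs^{K+1}.\tag{2}$$

Fix such a $\theta$, and put $y(s)=(u-T)(se^{i\theta})$. For $0\le j\le d$ consider the assertion:

> $(S_j)$ Along a subsequence there are $\sigma=\sigma_\nu\in(0,s_\nu]$ with $|y(\sigma)|\ge\sigma^{n_j}$ and $\|a_j\|_\sigma\ge\sigma^{n_j}$.

If the conclusion of the lemma fails, then (1) gives $(S_{j_0})$ with $\sigma=s_\nu$. Assertion $(S_0)$ is false. It therefore suffices to show that $(S_j)$, for $j\ge1$, implies $(S_{j'})$ for some $j'<j$.

Write $n=n_j<K$. Some $i\le K$ satisfies $|a_{ij}|\sigma^i\ge\sigma^n$. The coefficients are bounded and $\sigma\to0$, so $i\le n$. Hence
$$\|a_j\|_s\ge s^n\qquad(0<s\le\sigma).$$
For fixed $\nu$ we have $y(s)=O(s^{K+1})$ as $s\to0$, whereas $|y(\sigma)|>\sigma^{n+1}$. So there is $s\in(0,\sigma)$ with $|y(s)|=s^{n+1}$.

At $\tau=se^{i\theta}$, inequality (2) gives $|a_j|\ge cs^n$. Also
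$$\Big|\sum_{l>j}a_ly^l\Big|\le C|y|^{j+1}=Cs^{n+1}|y|^j.$$
Since $Q(\tau,y)=0$, some $j'<j$ satisfies $|a_{j'}||y|^{j'}\ge cs^n|y|^j$. Therefore
$$|a_{j'}(\tau)|\ge cs^{n+j(n+1)}=cs^{n_{j-1}-1}.$$
By (2), $\|a_{j'}\|_s\ge s^{n_{j-1}}\ge s^{n_{j'}}$. Moreover $|y(s)|=s^{n+1}\ge s^{n_{j'}}$. Making $j'$ constant along a subsequence gives $(S_{j'})$. ∎

## 4. Reflection systems

In §§4–6, $M'$ is globally defined by $\rho$. Let $\mathcal M\subset\mathbb C^N_z\times\mathbb C^N_\zeta$ be the complexification of $M$, defined near the points $\hat q=(q,\bar q)$. For a holomorphic germ $f$, put $\bar f(\zeta)=\overline{f(\bar\zeta)}$ and
$$J^mf(z,\zeta)=\big(\partial^\alpha f(z),\partial^\alpha\bar f(\zeta)\big)_{|\alpha|\le m}.$$

A *reflection system* of order $m$ is a $\mathbb C^{N'}$-valued function $R(z,\zeta,z',\Lambda,w)$. Here $(z,\zeta)$ and $(z',\zeta)$ lie in $\mathcal M$, the variable $\Lambda$ ranges over values of $J^m$, and $w\in\mathbb C^{N'}$. We require $R$ to be polynomial in the entries of $\Lambda$ of positive order. Its coefficients must be holomorphic near every point
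$$z=z'=p,\quad\zeta=\bar p,\quad\Lambda_0=(p',\bar p'),\quad w=p',\qquad (p,p')\in M\times M'.$$

A CR map $f$ into $M'$ is *$R$-regular at $q$* if it is real-analytic near $q$,
$$R\big(z,\zeta,z',J^mf(z',\zeta),f(z)\big)=0\tag{3}$$
for all $(z,\zeta),(z',\zeta)\in\mathcal M$ near $\hat q$, and $\partial_wR$ is invertible there.

**Proposition 6.** *Let $f$ be a $C^{2N'+1}$ CR map from a nonempty open set $V_0\subset M$ into $M'$.*

*(i) There is a nonempty open set $V\subset V_0$ such that either $f$ is deformable at every point of $V$, or, for some reflection system $R$, $f$ is $R$-regular at every point of $V$.*

*(ii) If $V_0$ is connected and $f$ is real-analytic, then $V$ can be taken dense in $V_0$.*

*(iii) Each point of $M\times M'$ has a neighbourhood such that, for maps with graph in that neighbourhood, $R$ can be taken from a fixed finite set.*

*Proof.* **Expressions.** An *expression* is a polynomial, with coefficients real-analytic on $M$, in:

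- the coordinates $w$;
- $\rho$ and its partial derivatives, evaluated at $(w,\bar f)$;
- the symbols $\overline{\partial^\beta f}$ and $\overline{\partial^\beta h_\alpha}$.

The $h_\alpha$ are auxiliary CR maps. They are defined after the first phase below and are not used before then. The *order* of an expression is the largest $|\beta|$ occurring in it. Substituting the actual maps turns an expression into a function $A(x,w)$, holomorphic in $w$. Call $A$ a *relation* if $A(x,f(x))\equiv0$ on the current open set $V$.

Let $\bar L_1,\dots,\bar L_N$ be real-analytic fields spanning $T^{0,1}M$, for instance the orthogonal projections of the $\partial/\partial\bar z_j$. They act on expressions by the chain rule, with $w$ fixed, and raise the order by at most one. They send relations to relations, because $f$ is CR.

**An elimination procedure.** A *state* consists of a nonempty open set $V$, a splitting $w=(w',w'')\in\mathbb C^r\times\mathbb C^{N'-r}$ of the coordinates, and relations $\Theta=(\Theta_1,\dots,\Theta_r)$. We require that $\Theta_i$ has order less than $i$, and that $\Delta=\det\partial_{w'}\Theta$ is nonzero on the graph of $f$ over $V$. For $r=0$ put $\Delta=1$.

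The implicit function theorem gives $D(x,t)$ near $V\times\{0\}$, holomorphic in $t\in\mathbb C^{N'-r}$, with
$$\Theta(x,D)=0,\qquad D''=f''(x)+t,\qquad D(x,0)=f(x).$$
For an expression $A$, put $\xi_bA=\det\partial(\Theta,A)/\partial(w',w''_b)$. Then
$$(\xi_bA)(x,D)=\Delta(x,D)\,\partial_{t_b}\big[A(x,D)\big].\tag{4}$$

Given a set $\mathcal G$ of relations of order zero, the *tests* are the expressions
$$\xi_{b_1}\cdots\xi_{b_l}A,\qquad l\ge0,\quad A\in\mathcal G\cup\{\bar L_j\Theta_i\}.$$
They have order at most $r$, and those with $l=0$ are relations.

Suppose some test is not a relation. Then there are a test $B$ and an index $b$ such that $B$ is a relation and $\xi_bB$ is not. Append $B$ to $\Theta$, move $w''_b$ into $w'$, and remove from $V$ the zeros of $(\xi_bB)(x,f(x))$. This is a state with $r$ increased by one.

After finitely many steps, all tests are relations. By (4), every $A\in\mathcal G\cup\{\bar L_j\Theta_i\}$ then satisfies $A(x,D(x,t))\equiv0$, since its Taylor series in $t$ vanishes. Apply $\bar L_j$ to $\Theta(x,D)=0$. Since $\bar L_jD''=0$, we obtain $\partial_{w'}\Theta\cdot\bar L_jD'=0$. Thus **$D$ is CR, and every member of $\mathcal G$ vanishes along $D$**.

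**First phase.** Start with $r=0$, $V=V_0$ and $\mathcal G=\{\rho(w,\bar f)\}$. Denote the outcome by $\Theta^1,\Delta^1,D^1$, and write
$$D^1(x,t)=f(x)+\sum_{\alpha\ne0}h_\alpha(x)t^\alpha.$$
The $h_\alpha$ are CR and of class at least $C^{N'+1}$. We have $\rho(D^1,\bar f)=0$. Since $\rho$ is real, also $\rho(f,\overline{D^1})=0$.

**Second phase.** Continue from the state just reached. Now let $\mathcal G$ consist of the Taylor coefficients in $\bar t$ of
$$\rho\Big(w,\ \bar f+\sum\overline{h_\alpha}\,\bar t^\alpha\Big).$$
These are relations of order zero. The outcome $\Theta^2,D^2$ satisfies
$$\rho\big(D^2(x,t),\overline{D^1(x,t')}\big)=0$$
for all small $t,t'$. Since $D^2$ also solves $\Theta^1=0$, each $D^2(x,t)$ equals some $D^1(x,t')$. Hence $D^2$ takes values in $M'$.

If the final $r$ is less than $N'$, restricting $D^2$ to a coordinate axis in $t$ shows that $f$ is deformable at every point of $V$.

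Suppose instead that $r=N'$. Solving $\Theta^2=0$ expresses $f$ analytically in terms of $x$ and finitely many conjugates of CR functions. By (F2), $f$ is real-analytic on $V$, and hence so are the $h_\alpha$.

**Removing the auxiliary maps.** A *jet polynomial* is a polynomial in the $\partial^\gamma f$ and their conjugates, $\gamma\ne0$, with coefficients real-analytic in $(x,f)$ near $M\times M'$. Formula (4), applied in the final state of the first phase, gives
$$\alpha!\,h_\alpha(x)=\big[(\xi/\Delta^1)^\alpha w\big](x,f(x)).$$
Consequently, whatever the outcome of the second phase,
$$\partial^\beta h_\alpha=B_{\alpha\beta}\big/\Delta^1(x,f(x))^{n_{\alpha\beta}},\tag{5}$$
where $B_{\alpha\beta}$ is a vector of jet polynomials of order at most $N'+|\beta|$. It depends only on the choices made in the first phase.

In the case $r=N'$, conjugate and complexify (5). The left side depends only on $\zeta$. We may therefore evaluate the right side at any nearby point $(z',\zeta)\in\mathcal M$. Substitute this into the complexified identity $\Theta^2=0$ at $(z,\zeta)$, and clear denominators. The denominators are nonzero and independent of $w$. The result is an identity (3) with $\partial_wR$ invertible. This proves (i).

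For (ii) and (iii), evaluate each test at $w=f(x)$, substitute (5), and clear denominators. We obtain a jet polynomial of order at most $2N'$ that depends only on the test and the preceding choices. On $V$, it has the same zeros as the test.

Under the hypotheses of (ii), these jet polynomials are real-analytic functions on $V_0$. So every set removed from $V$ is nowhere dense, which proves (ii).

For (iii), take a small compact coordinate box around the given point in $M\times\mathbb C^{N'}$. The ring of analytic functions near this box is Noetherian [Fr]. Hence so is the ring of jet polynomials of order at most $2N'$ over it. At each step, finitely many tests therefore generate the ideal of all tests.

If some test is not a relation, then one of these generators is not. We can then choose $B$ by deleting some of the leftmost operators $\xi$ from that generator. Thus each step needs only finitely many possible choices, including the choice to end a phase. There are at most $N'+2$ steps, so only finitely many systems $R$ arise. ∎

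## 5. Segre chains ending on a prescribed line

Fix $(p,p')\in M\times M'$. Complexify local frames of $T^{1,0}M$ and $T^{0,1}M$ to holomorphic vector fields $X_i$ on $\mathcal M$ near $\hat p$. The flow of each $X_i$ preserves either $\zeta$ or $z$. Since $M$ is real-analytic and minimal, the iterated brackets of the $X_i$ span $T_{\hat p}\mathcal M$.

**Lemma 7.** *There are an integer $\kappa\ge1$, indices $i_1,\dots,i_l$, and holomorphic functions $t_j(\tau,x,v)$ near $(0,\hat p,0)\in\mathbb C\times\mathcal M\times\mathbb C^N$, vanishing at $\tau=0$, such that the chain*
$$x_0=x,\qquad x_j=\exp(t_jX_{i_j})(x_{j-1})$$
*satisfies $z(x_l)=z(x)+\tau^\kappa v$.*

*Proof.* Let $X$ be an iterated bracket of length $b$. The corresponding commutator of flows, with independent times $t_1,\dots,t_b$, is the identity whenever one of the times vanishes. In local coordinates it has the form
$$x\mapsto x+t_1\cdots t_b\big(\pm X(x)+O(t)\big).$$
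The projection $z:\mathcal M\to\mathbb C^N$ is a submersion. Choose $N$ brackets whose images under $dz$ form a basis at $\hat p$, and let $\kappa$ be their greatest length.

For the $j$-th bracket, of length $b$, use the times $(y_j\tau^{\kappa-b+1},\tau,\dots,\tau)$. Compose the $N$ commutators. The endpoint has $z$-coordinate $z(x)+\tau^\kappa S(\tau,x,y)$, where $S$ is holomorphic and $S(0,x,\cdot)$ is an invertible linear map. Solve $S=v$ for $y$. ∎

Now let $R$ be a reflection system of order $m$. For $f$ holomorphic near $q\in M$, start the chain at $\hat q$ and put
$$\lambda_f(q)=\big(\hat q,J^{lm}f(\hat q)\big),\qquad U_{f,q,v}(\tau)=\big(J^{(l-j)m}f(x_j)\big)_{j=1}^l.$$
Let $G(U)$ denote the $f$-entry of the last block of $U$. Then
$$G(U_{f,q,v}(\tau))=f(q+\tau^\kappa v).\tag{6}$$
By the chain rule, the Taylor coefficients of $U_{f,q,v}$ of order at most $K$ are continuous functions of $q$, $v$ and $J^{lm+K}f(\hat q)$.

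**Lemma 8.** *There is a definable holomorphic map $E(\tau,v,\lambda,U)$, with as many components as $U$, having the following property. If $f$ is $R$-regular at $q$ and $(q,f(q))$ is near $(p,p')$, then for small $\tau$,*
$$E\big(\tau,v,\lambda_f(q),U_{f,q,v}(\tau)\big)=0,\qquad \det\partial_UE\ne0.$$
*In the domain of $E$, the variables $\tau$ and $v$, the base point, and the jet entries of order zero range over fixed small open balls. The other jet entries are unrestricted.*

*Proof.* Suppose the $j$-th flow preserves $\zeta$, so that $x_{j-1}=(z',\zeta)$ and $x_j=(z,\zeta)$. The $\bar f$-entries of the $j$-th block equal the corresponding entries of the preceding block. For $j=1$, the preceding block is supplied by $\lambda$.

For the $f$-entries, choose holomorphic vector fields $Y_i$ on the manifold of triples $(z,\zeta,z')$ near $(p,\bar p,p)$, with $Y_iz_a=\delta_{ia}$. Use (3) together with its derivatives by $Y^\alpha$, for $0<|\alpha|\le(l-j)m$. These have the form
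$$\partial_wR\cdot\partial^\alpha f(z)+\big(\text{terms in }\partial^\beta f(z),\ |\beta|<|\alpha|,\text{ and in }J^{m+|\alpha|}f(z',\zeta)\big)=0.$$
If the flow preserves $z$, use the conjugate of (3) in the same way.

Together these equations form $E$. Its Jacobian in $U$ is block triangular, with invertible diagonal blocks at $\tau=0$. It is polynomial in the jet entries of positive order, so it is definable after shrinking the balls. ∎

## 6. Limits of regular points

**Proposition 9.** *Let $R$ be a reflection system and $(p,p')\in M\times M'$. There are an integer $k$ and a neighbourhood $\mathcal N$ of $(p,p')$ with the following property. Suppose $f$ is a $C^k$ CR map into $M'$, defined near $q_0$, with $(q_0,f(q_0))\in\mathcal N$. If $f$ is $R$-regular at points $q_\nu\to q_0$, then $f$ is real-analytic near $q_0$.*

*Proof.* Take $E$ and $\mathcal N$ from Lemma 8. Let $W(v,\lambda)$ be the closure, within the domain of $E$, of
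$$\{(\tau,U):E(\tau,v,\lambda,U)=0,\ \det\partial_UE\ne0\}.$$
It is the union of those irreducible components of $\{E=0\}$ on which the determinant is not identically zero. So, if nonempty, it is a complex analytic set of pure dimension one, and the determinant has discrete zeros on it.

These sets form a definable family. By (O1), there is a bound $d_0$ for the number of isolated points in the intersection of any $W(v,\lambda)$ with any affine hyperplane. Put $K=\max_{d\le d_0}K(d)$, and require $k\ge lm+K$. We will increase $k$ once more, again depending only on $E$.

By (F1), extend $f$ to $V+\Gamma$, where $V$ is a neighbourhood of $q_0$ in $M$. Choose an open ball $B\subset\Gamma$ of small vectors, and $\eta>0$, such that
$$(se^{i\theta})^\kappa v\in\Gamma\qquad(v\in B,\ 0<s\le\eta,\ |\theta|<\eta).$$
Write $\lambda_\nu=\lambda_f(q_\nu)$.

**Step 1: continuation along rays of uniform length.** *Fix $v\in B$. Every subsequence has a further subsequence with the following property. For all but countably many $\theta$, there is $r>0$ such that, for large $\nu$, the germ $U_\nu=U_{f,q_\nu,v}$ continues analytically along $[0,re^{i\theta}]$, with $E=0$ and $\det\partial_UE\ne0$.*

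The Taylor coefficients of $U_\nu$ up to order $K$ converge, because $f$ is $C^k$. Translate the $U$-coordinates so that $U_\nu(0)\to0$. Put
$$\gamma_\nu(\tau)=(\tau,U_\nu(\tau))\in\mathbb C^L,\qquad W_\nu=W(v,\lambda_\nu).$$
Fix a small closed ball about $0\in\mathbb C^L$. Along a subsequence, the intersections of the $W_\nu$ with this ball converge to a compact set $W_\infty$. By (O2), it is definable and has real dimension at most two.

Consider pairs $(y,\ell)$, where $y\in W_\infty\setminus\{0\}$ and $\ell$ is a complex linear form with $\ell(y)=0$. They form a definable set of real dimension at most $2+(2L-2)=2L$. Hence $W_\infty\cap\ker\ell$ is finite for generic $\ell$. Choose a basis of such forms.

For each $\ell$ in this basis, identify $\mathbb C^L$ with $\ker\ell\times\mathbb C$, with last coordinate $u=\ell$. Choose a small ball $B_\ell\subset\ker\ell$ about $0$, and a small $\delta>0$, such that $\partial B_\ell\times\{|u|\le\delta\}$ misses $W_\infty$. It then misses $W_\nu$ for large $\nu$. Therefore
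$$\ell:\ W_\nu\cap\big(B_\ell\times\{|u|<\delta\}\big)\longrightarrow\{|u|<\delta\}$$
is proper, and so is a branched covering. Its degree $d$ lies between $1$ and $d_0$, and we may assume it is constant.

Taking the product over a fibre, with multiplicities, define
$$P_\nu(\tau,u)=\prod_{\ell(y)=u}\big(\tau-\tau(y)\big).$$
This polynomial is monic of degree $d$, with uniformly bounded holomorphic coefficients. It satisfies $P_\nu(\tau,\ell(\gamma_\nu(\tau)))=0$. Apply Lemma 5 to $\ell\circ\gamma_\nu$, successively for each $\ell$ in the basis.

Exclude the finitely many directions given by that lemma. Exclude also the arguments of the nonzero $\tau$-coordinates of zeros of $\det\partial_UE$ on all the $W_\nu$. These form a countable set. Fix any remaining $\theta$, and a closed ball $\mathcal B$ about $0$ contained in every $B_\ell\times\{|u|<\delta\}$.

The germ $\gamma_\nu$ continues along the ray for as long as it stays in $\mathcal B$. Indeed, suppose it is defined for $0\le s<s_*$ with values in $\mathcal B$. Any cluster point as $s\to s_*$ lies in $W_\nu$ and has nonzero determinant, by the choice of $\theta$. Near that point, $\{E=0\}$ is a graph over $\tau$. This graph continues $\gamma_\nu$ past $s_*$.

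Let $s_\nu$ be the first time at which the continuation reaches $\partial\mathcal B$. If $s_\nu\to0$ along a subsequence, Lemma 5 gives $\ell(\gamma_\nu(s_\nu e^{i\theta}))\to0$ for every $\ell$ in the basis. This is impossible on $\partial\mathcal B$. So $\liminf s_\nu>0$, which proves Step 1.

**Step 2: definability on a cone.** Return to the original $U$-coordinates. Let $\Sigma_\lambda$ be the closure of
$$\big\{(\theta,v,s,G(U)):\ |\theta|\le\pi,\ s\ge0,\ E(se^{i\theta},v,\lambda,U)=0,\ \det\partial_UE\ne0\big\}.$$
This is a uniformly bounded definable family depending only on $E$. Before taking the closure, the fibres over $(\theta,v,s)$ are finite. So $\dim\Sigma_\lambda\le2N+2$.

Pass to a subsequence with $\Sigma_{\lambda_\nu}\to\Sigma_\infty$. By (O2), $\Sigma_\infty$ has dimension at most $2N+2$ and belongs to a definable family depending only on $E$. Put
$$F(\theta,v,s)=f\big(q_0+s^\kappa e^{i\kappa\theta}v\big).$$

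Apply Step 1 within this subsequence, with $v\in B$ and $|\theta|<\eta$. By boundary uniqueness, the holomorphic germ of $f$ at $q_\nu$ agrees with the wedge extension. By (6) and the identity theorem, the continuation therefore satisfies
$$G(U_\nu(se^{i\theta}))=f\big(q_\nu+s^\kappa e^{i\kappa\theta}v\big)\qquad(0\le s\le\min(r,\eta)).$$
Let $\nu\to\infty$. For each $v\in B$ and all but countably many $\theta\in(-\eta,\eta)$, we obtain
$$(\theta,v,s,F(\theta,v,s))\in\Sigma_\infty\tag{7}$$
for all sufficiently small $s\ge0$.

For $n\ge1/\eta$, let $A_n$ be the set of $(\theta,v)\in(-\eta,\eta)\times B$ for which (7) holds on $0\le s\le1/n$. These sets are relatively closed. If all were nowhere dense, the Kuratowski–Ulam theorem would give a $v$ for which all their $\theta$-sections are nowhere dense. These sections cover an interval up to a countable set, contradicting Baire's theorem. Hence (7) holds on some product $O\times(0,\varepsilon)$, with $O$ nonempty and open.

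Fix a real coordinate of $G$, and project away the other coordinates of $G$. Take a cell decomposition of the whole resulting family, compatible with $\{s=0\}$. Order the variables as the family parameter, then $(\theta,v)$, then $s$, then the chosen coordinate.

After shrinking $O$ and $\varepsilon$, the product $O\times(0,\varepsilon)$ is connected and lies in one open cell of the induced decomposition of $(\theta,v,s)$-space. By the dimension bound, the projection of $\Sigma_\infty$ over this cell is a finite union of disjoint continuous graphs. The corresponding coordinate of $F$ is continuous, so it agrees with one of them.

Repeat this for every real coordinate. We conclude that $F$ agrees on a product $O\times(0,\varepsilon)$ with a member of one of finitely many definable families of maps. These families depend only on $E$.

**Step 3: analyticity.** Choose $\theta_0$ and a complex basis $v_1,\dots,v_N$ of $\mathbb C^N$ such that $\{\theta_0\}\times\operatorname{conv}(v_1,\dots,v_N)\subset O$. For $t\in\mathbb R^N$ near $0$, put
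$$\varphi(t)=f\Big(q_0+e^{i\kappa\theta_0}\sum_jt_j^2v_j\Big).$$
By (F1), $\varphi$ is $C^k$. For $t\ne0$,
$$\varphi(t)=F\Big(\theta_0,\ |t|^{-2}\sum_jt_j^2v_j,\ |t|^{2/\kappa}\Big).$$
Regard $\theta_0$, the $v_j$ and $f(q_0)$ as additional parameters. Then $\varphi$ agrees near $0$ with a member of one of finitely many definable families depending only on $E$. Choose $k$ large enough for (O3) to apply to these families. It follows that $\varphi$ is real-analytic at $0$.

Since $\varphi$ is even in each variable, it is a convergent power series in $t_1^2,\dots,t_N^2$. So there is a holomorphic germ $H$ at $q_0$ that agrees with $f$ on
$$\Big\{q_0+e^{i\kappa\theta_0}\sum_jy_jv_j:\ y_j>0\text{ small}\Big\}.$$
This is a totally real submanifold of dimension $N$ inside the wedge. Hence $f=H$ on a smaller connected set of the form $V+\Gamma$. By continuity, $f=H$ on $M$ near $q_0$. ∎

## 7. Proofs of the main results

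**Theorem 1(a).** The statement is local, so we may assume that $M'$ is globally defined. Since $M'$ contains no complex curve, no map into it is deformable.

Let $k\ge2N'+1$. By Proposition 6(i) and (iii), $q$ is a limit of $R$-regular points of the given map, for some $R$ in a fixed finite set. Apply Proposition 9, taking the largest of the finitely many integers and the intersection of the neighbourhoods. ∎

**Theorem 1(b).** Let $f\ne g$ be analytic germs $(M,q)\to(M',q')$ with the same $k$-jet. We bound $k$ independently of the germs.

Choose a component $i$ and a small $v$ such that
$$\psi_q(\tau)=(f_i-g_i)(q+\tau^\kappa v)\not\equiv0.$$
This function vanishes at $0$ to order greater than $k$. Choose a small $r$ such that it has no zeros on $|\tau|=r$. We may also assume that, for all $q_1\in M$ near $q$, the maps $U_{f,q_1,v}$ and $U_{g,q_1,v}$ are holomorphic near $|\tau|\le r$ and stay in the domains of the finitely many maps $E$.

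Applying Proposition 6 twice, choose $q_1$ close to $q$ at which $f$ is $R$-regular and $g$ is $\tilde R$-regular, with both systems in the fixed finite set. The equations $E=0$ and $\tilde E=0$ of Lemma 8 then hold on the whole disc. Their two determinants are nonzero at $0$, so they have finitely many zeros there.

By Rouché's theorem, for a generic small $c$, the equation $\psi_{q_1}=c$ has more than $k$ distinct solutions in the disc, none of them a zero of either determinant. By the implicit function theorem, each solution gives an isolated point of
$$\big\{(\tau,U,\tilde U):\ E(\tau,v,\lambda_f(q_1),U)=0,\ \tilde E(\tau,v,\lambda_g(q_1),\tilde U)=0,\ G_i(U)-G_i(\tilde U)=c\big\}.$$
These sets belong to finitely many fixed definable families. So (O1) bounds $k$. ∎

**Theorem 2.** The set of deformable points is open. Suppose it is not dense. By Proposition 6(i), there is a nonempty connected open set on which $f$ is analytic and nowhere deformable. Let $V_0$ be the connected component containing it in the open set where $f$ is analytic.

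By Proposition 6(ii), for some reflection system $R$ the $R$-regular points are dense in $V_0$. Since $f$ is $C^\infty$, Proposition 9 shows that $f$ is analytic at every point of the closure of $V_0$ in $M$. Thus $V_0$ is open and closed, and $V_0=M$. ∎

**Corollary 3.** Suppose $f$ is not analytic. The surjectivity hypotheses hold on a nonempty open set, on which $f$ is an open map. The finitely nondegenerate points form a dense open subset of $M'$ [BER2, Chapter XI]. By Theorem 2, there is therefore a point $q$ where the surjectivity hypotheses hold, $f$ has a deformation $D$, and $M'$ is finitely nondegenerate at $f(q)$.

Let $r_j$ be local defining functions of the manifold $M'$, with independent differentials. The map $a(x)=\partial_tD(x,0)$ is CR and satisfies $a\cdot(\partial_wr_j)\circ f=0$. Every $(0,1)$ vector field $\bar L'$ on $M'$ lifts to a $(0,1)$ field on $M$ near $q$. Applying these lifts gives
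$$a(q)\cdot(\bar L'^{\alpha}\partial_wr_j)(f(q))=0\qquad\text{for all }\alpha,j.$$
By finite nondegeneracy, the vectors $(\bar L'^{\alpha}\partial_wr_j)(f(q))$ span $\mathbb C^{N'}$. Hence $a(q)=0$, a contradiction. ∎

**Corollary 4.** Compact real-analytic subsets of complex Euclidean space contain no complex curves [DF]. Thus $\partial\Omega$ is minimal, and Theorem 1 applies to the target $\partial\Omega'$. Compactness of $\partial\Omega\times\partial\Omega'$ gives a single $k$. The boundary map is then real-analytic and CR, so it extends holomorphically near $\partial\Omega$. By boundary uniqueness, this extension agrees with the given map inside $\Omega$. ∎
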